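\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{\bf Localization for the Almost Mathieu Operator:\\ an Exact Criterion for All Frequencies and All Phases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For the almost Mathieu operator with potential $v_n=2\lambda\cos2\pi(\theta+n\alpha)$ and $|\lambda|>1$, Jitomirskaya and Liu located the transition from singular continuous spectrum to Anderson localization at $\ln|\lambda|=R(\alpha,\theta)$, and left the transition line itself open. We determine the spectral type for every $|\lambda|>1$, every irrational $\alpha$ and every $\theta$. The spectrum is pure point if both series $\sum_{n\ge1}\prod_{j=1}^n|v_0-v_{\pm j}|^{-2}$ converge (a vanishing factor is omitted), and purely singular continuous otherwise. Anderson localization holds if and only if their terms decay exponentially.
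\end{abstract}

\section{Introduction}
We study the almost Mathieu operator (AMO), which acts on $\ell^2(\Z)$ by
\begin{equation}
(H_{\lambda,\alpha,\theta}u)_n=u_{n+1}+u_{n-1}+v_nu_n,\qquad v_n=2\lambda\cos2\pi(\theta+n\alpha).
\end{equation}
It describes a lattice electron in a constant magnetic field. Its parameters are the coupling $\lambda$, the phase $\theta$, and the frequency $\alpha$, which is always irrational in this paper. Anderson localization means pure point spectrum with exponentially decaying eigenfunctions.

The spectrum is purely absolutely continuous for $|\lambda|<1$ \cite{A} and purely singular continuous for $|\lambda|=1$ \cite{J2}. For $|\lambda|>1$ the answer depends on arithmetic. Let $p_m/q_m$ be the convergents of $\alpha$, and let
\[
\beta=\beta(\alpha)=\limsup_{m\to\infty}\frac{\ln q_{m+1}}{q_m}.
\]
Jitomirskaya \cite{J1} proved Anderson localization for Diophantine $\alpha$ and a.e.\ $\theta$. For general $\alpha$ and a.e.\ $\theta$, it was obtained for $|\lambda|>e^{16\beta/9}$ by Avila and Jitomirskaya \cite{AJ1}, for $|\lambda|>e^{3\beta/2}$ by Liu and Yuan \cite{LY}, and for $|\lambda|>e^{\beta}$ by Avila, You and Zhou \cite{AYZ} and by Jitomirskaya and Liu \cite{JL1}. Resonant phases were treated in \cite{JL2,L1,L2}, and other analytic potentials in \cite{GJ1,GJ2}.

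To state the strongest known result, put
\begin{equation}\label{psi}
\psi_0=1,\qquad \psi_{\pm n}=\psi_{\pm n}(\theta)=\prod_{j=1}^n\frac1{v_0-v_{\pm j}}\quad(n\ge1).
\end{equation}
If $2\theta\in\alpha\Z+\Z$, one denominator may vanish, and we then omit that factor. Define $R=R(\alpha,\theta)$, which does not depend on $\lambda$, by
\[
\limsup_{|n|\to\infty}\frac{\ln|\psi_n|}{|n|}=R-\ln|\lambda| .
\]
Jitomirskaya and Liu \cite{JL3} recently proved, for all $\alpha$ and $\theta$, Anderson localization when $\ln|\lambda|>R$ and purely singular continuous spectrum when $0<\ln|\lambda|<R$; see also \cite{X}. One has $R=\beta$ for a.e.\ $\theta$, and $R=2\beta$ when $2\theta\in\alpha\Z+\Z$ \cite[(1.6)]{JL3}.

This leaves the line $\ln|\lambda|=R$. Avila, Jitomirskaya and Zhou \cite{AJZ} showed by examples that both spectral types occur on it, and \cite[Remark 1.2]{JL3} leaves the general case open, without a conjecture. We settle it, with no condition on the frequency or the phase.

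\begin{theorem}[\textbf{Main Theorem}]\label{main}
Let $|\lambda|>1$, $\alpha\in\R\setminus\mathbb Q$ and $\theta\in\R$.
\begin{itemize}
\item[(i)] If $\sum_{n\in\Z}|\psi_n|^2<\infty$, then $H_{\lambda,\alpha,\theta}$ has pure point spectrum.
\item[(ii)] If $\sum_{n\in\Z}|\psi_n|^2=\infty$, then $H_{\lambda,\alpha,\theta}$ has purely singular continuous spectrum.
\item[(iii)] Anderson localization holds if and only if $\ln|\lambda|>R(\alpha,\theta)$. Otherwise no eigenfunction decays exponentially.
\end{itemize}
\end{theorem}

Thus the spectral type of the AMO is determined for all values of the parameters, and it is never mixed. What is new is the case $\ln|\lambda|=R$; off this line the statement is that of \cite{JL3}. For $2\theta\notin\alpha\Z+\Z$ we also show that the eigenfunctions lie in exactly the same weighted $\ell^1$ algebras as $\psi$ (Theorem \ref{T1}).

The criterion simplifies in two cases. If $2\theta\in\alpha\Z+\Z$, the spectrum is pure point if and only if
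\[
\sum_m\Big(\frac{q_{m+1}}{q_m}\Big)^4|\lambda|^{-2q_m}<\infty .
\]
For instance, if $q_{m+1}\asymp m^{-s}q_m|\lambda|^{q_m/2}$, then $\ln|\lambda|=R$ for every $s$, and the spectrum is pure point exactly when $s>1/4$. The case $\beta=0$, where only phase resonances occur, is Corollary \ref{cor}.

Let us compare our method with the earlier ones. The proofs in \cite{J1,AJ1,LY,JL1,JL3} estimate Green functions by Lagrange interpolation. They lose factors $e^{o(n)}$, which is too much on the transition line. We use instead that $(\psi_n)_{n\ge0}$ is an eigenvector of the triangular operator $u\mapsto u_{n-1}+v_nu_n$. From $\psi$, or from any eigenfunction of the AMO, we build a subspace invariant under both the shift and $H_{\lambda,\alpha,\theta}\oplus H_{\lambda,\alpha,-\theta}$. Its orthogonal projection turns out to be a compact perturbation of a half-line projection. Starting from $\psi$, this gives an injective compact operator commuting with the AMO. Starting from an eigenfunction, it gives $\psi\in\ell^2$ by an index argument. The construction degenerates when $2\theta\in\alpha\Z+\Z$, and there we use a three-term recurrence along the multiples of $q_m$.

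Several ingredients come from earlier work. The triangular operator is the Aubry dual of Sarnak's model \cite{S}, and Riedel \cite{Ri} studied eigenfunctions of the AMO through commuting operators. The passage from a subspace to a unitary loop is the Grassmannian model of \cite{PS}. Approximate conjugacies were built from truncated solutions in \cite{AJ2}, and non-resonant modes are removed as in \cite{HY}. In \S5 we use the interpolation method of \cite{J1}, an approximate Chambers formula, and the trace identity behind \cite[Lemma 3.1]{GJ2}. The doubling of the Gordon exponent by reflection symmetry is due to Liu \cite{L2}.

The paper is arranged in the following way. In \S2 we reduce the Main Theorem to two more precise statements and collect known facts. In \S3 we prove a regularity theorem for measurable conjugacies, which supplies the compactness. In \S4 we treat $2\theta\notin\alpha\Z+\Z$, and in \S5 the remaining phases.

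\section{Preliminaries and some known results}
Replacing $\theta$ by $\theta+\frac12$ if necessary, we assume $\lambda>1$. Write $L=\ln\lambda$, $H_\theta=H_{\lambda,\alpha,\theta}$, $\T=\R/\Z$, $e(x)=e^{2\pi ix}$, and $\|x\|=\dist(x,\Z)$ for real $x$. We denote by $w$ the function $e(x)$ on $\T$, and also multiplication by it. Positive constants $c,C$ may change from line to line.

A \emph{weight} is an even function $\omega:\Z\to[1,\infty)$ with $\omega(n+k)\le\omega(n)\omega(k)$. The space $\ell^1_\omega=\{u:\sum\omega(n)|u_n|<\infty\}$ is a convolution algebra. We prove the following two theorems.

\begin{theorem}\label{T1}
Let $2\theta\notin\alpha\Z+\Z$.
\begin{itemize}
\item[(i)] The following are equivalent: $\psi\in\ell^2$; $H_\theta$ has an eigenvalue; $H_\theta$ has pure point spectrum.
\item[(ii)] For each weight $\omega$ the following are equivalent: $\psi\in\ell^1_\omega$; $H_\theta$ has an eigenfunction in $\ell^1_\omega$; $H_\theta$ has pure point spectrum and all its eigenfunctions lie in $\ell^1_\omega$.
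\end{itemize}
\end{theorem}

\begin{theorem}\label{T2}
Let $2\theta\in\alpha\Z+\Z$ and $a_m=\lambda^{-q_m}(q_{m+1}/q_m)^2$. The following are equivalent: $\sum a_m^2<\infty$; $\psi\in\ell^2$; $H_\theta$ has an eigenvalue; $H_\theta$ has pure point spectrum. If some eigenfunction decays exponentially, then $L>2\beta$.
\end{theorem}

These imply the Main Theorem. Indeed, $H_\theta$ has no absolutely continuous spectrum for $\lambda>1$ and any $\theta$ \cite{LS}, so (i) and (ii) follow. For $2\theta\notin\alpha\Z+\Z$, part (iii) is Theorem \ref{T1}(ii) with $\omega(n)=e^{c|n|}$. For $2\theta\in\alpha\Z+\Z$ we have $R=2\beta$. The necessity of $L>2\beta$ is then in Theorem \ref{T2}, and its sufficiency is the main theorem of \cite{L1}.

Put $\sigma_j=|2\sin\pi j\alpha|$, $s_j=|2\sin\pi(2\theta+j\alpha)|$ and $S_n=\sigma_1\cdots\sigma_n$. Then $|v_0-v_j|=\lambda\sigma_js_j$.

\begin{lemma}\label{shift}
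The conditions $\psi\in\ell^2$ and $\psi\in\ell^1_\omega$ are invariant under $\theta\mapsto\theta\pm\alpha$.
\end{lemma}
\begin{proof}
The substitution replaces $s_j$ by $s_{j\pm2}$. So for large $n>0$,
\[
|\psi_n(\theta+\alpha)|=C\sigma_{n+1}\sigma_{n+2}|\psi_{n+2}(\theta)|,\qquad
|\psi_n(\theta-\alpha)|=C's_{n-1}s_n|\psi_n(\theta)|.
\]
For negative indices use $\psi_{-n}(\theta)=\psi_n(-\theta)$.
\end{proof}

When $m$ is understood we write $q=q_m$, $Q=q_{m+1}$ and $h=q_m\alpha-p_m$. Recall that
\begin{equation}\label{cf}
\frac1{2Q}\le|h|\le\frac1Q,\qquad \|n\alpha\|\ge|h|\quad(0<|n|<Q).
\end{equation}
In particular $\|j\alpha\|\ge1/(2q)$ for $0<|j|<q$. Writing $n=lq+j$ with $|l|\le|n|/q$, we get
\begin{equation}\label{cf2}
\|n\alpha\|\ge\frac1{4q}\qquad\text{if }|n|\le Q/4\text{ and }q\nmid n.
\end{equation}

\begin{lemma}\label{sine}
Let $J$ be an interval of at most $q$ integers, and remove the smallest factor from $\prod_{j\in J}|2\sin\pi(x+j\alpha)|$. What remains is at least $q^{-C}$ if $|J|=q$, and at least $e^{-o(q)}$ in general, uniformly in $x$.
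\end{lemma}
The first bound is \cite[Lemma 9.7]{AJ1}. The second follows by extending $J$ to length $q$, because by unique ergodicity the product over any interval of length at most $q$ is at most $e^{o(q)}$.

Let $A$ be a continuous $2\times2$ matrix function on $\T$ with $|\det A|=1$. Put $A_n(x)=A(x+(n-1)\alpha)\cdots A(x)$ and $A_{-n}(x)=A_n(x-n\alpha)^{-1}$. Then $\frac1n\ln\|A_n\|$ converges a.e.\ to the Lyapunov exponent $L(A)$, and by \cite{F},
\begin{equation}\label{upper}
\sup_x\|A_n(x)\|\le e^{L(A)|n|+o(|n|)}.
\end{equation}
If $A$ is a trigonometric polynomial, then $e^{L(A)}$ is at least the spectral radius of its top coefficient \cite{Her}. For the transfer matrices of the AMO at an energy in the spectrum, $L(A)=L$ \cite{BJ}.

If $|\det M_1|=|\det M_2|=1$ and $\xi\in\C^2$, then
\begin{equation}\label{basic}
\|M_2M_1\|\,|\xi|\le\|M_1\|\,|M_2\xi|+\|M_2\|\,|M_1^{-1}\xi|.
\end{equation}
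To see this, choose $N$ with $\|N\|=1$ and $\tr(NM_2M_1)=\|M_2M_1\|$, and apply the identity $(\tr X)I=X+\adj X$, with $X=M_1NM_2$, to $\xi$.

Finally we recall some function theory. Let $H^p_-$ consist of the $L^p$ functions on $\T$ (scalar, vector or matrix valued) whose Fourier coefficients vanish for $n>0$. Let $P_-$ be the orthogonal projection onto $H^2_-$. Suppose that $\Gamma\subset L^2(\T,\C^d)$ is a closed subspace with $w^{-1}\Gamma\subset\Gamma$.
\begin{itemize}
\item[(F1)] If $\bigcap_{j\ge0}w^{-j}\Gamma=\{0\}$, then $\Gamma=UH^2_-(\C^k)$, where $U(x):\C^k\to\C^d$ is a measurable family of isometries. If $d=1$ and the intersection is nonzero, then $\Gamma=\mathbf 1_BL^2$ for a measurable set $B$. These are the Beurling--Lax and Wiener theorems \cite{Hel}.
\item[(F2)] A function is in VMO if its mean oscillation on arcs tends to zero uniformly with their length. If $U\in L^\infty\cap\mathrm{VMO}$, then $P_-U-UP_-$ is compact. This is due to Hartman and Sarason; see \cite[Chapter 1]{P}.
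\end{itemize}

\section{Regularity of measurable conjugacies}
\begin{theorem}\label{vmo}
Let $\beta<\infty$ and $D=\diag(e(\rho),e(-\rho))$ with $\rho\in\R$. Let $g:\T\to SU(2)$ be a trigonometric polynomial of degree one with $0<|\tr\hat g(1)|<1$. If $V:\T\to SU(2)$ is measurable and
\begin{equation}\label{coh}
DV(x+\alpha)=V(x)g(x)\quad\text{a.e.},
\end{equation}
then $V\in\mathrm{VMO}$.
\end{theorem}

The proof has three steps. In Step 1 we truncate $V$ at scale $q=q_m$ and obtain a smooth approximate solution $Y$. In Step 2 we remove the non-resonant part of the error. In Step 3 we show that $VY^{-1}$ stays close to $I$ along most orbits of length $q_{m+1}$. Throughout, $o(\cdot)$ refers to $m\to\infty$, and $|F|_r=\sum\|\hat F(n)\|e^{2\pi r|n|}$.

\medskip\noindent\textbf{Step 1: Truncation.}

\begin{lemma}\label{valley}
For large $m$, each of the intervals $\pm[q/8,q/4]$ contains an integer $k_\pm$ such that the Fourier coefficients of the first row of $V$ at $k_\pm-1,k_\pm,k_\pm+1$ are $O(e^{-cq})$.
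\end{lemma}
\begin{proof}
Since $\det g=1$, the matrix $\hat g(1)$ has rank one. Multiplying $g$ on both sides by constants in $SU(2)$ makes it $\diag(\kappa,0)$ with $\kappa>0$. The first row of the product is then $(\kappa w+b',b)$ with constants $b,b'$, and unitarity forces $b'=0$. So, after multiplying $V$ on the right by a constant, we may assume
\[
g=\begin{pmatrix}\kappa w&b\\-\bar b&\kappa w^{-1}\end{pmatrix}
\begin{pmatrix}\mu&\nu\\-\bar\nu&\bar\mu\end{pmatrix},\qquad |\mu|^2+|\nu|^2=1,\quad 0<|\kappa\mu|<1 .
\]
Let $\sum(y_n,z_n)w^n$ be the first row of $V$, and let $\zeta=e(\rho+n\alpha)$. Equation \eqref{coh} gives
\[
y_n=\frac{\kappa y_{n-1}-(\bar b+\zeta\bar\nu)z_n}{\zeta\bar\mu},\qquad
z_{n+1}=\frac{\zeta\mu z_n-(b+\zeta\nu)y_n}{\kappa}.
\]
Thus the bounded sequence $\xi_n=(y_{n-1},z_n)^T$ satisfies $\xi_{n+1}=A(\rho+n\alpha)\xi_n$. Here $A$ is a trigonometric polynomial of degree one with determinant $\mu/\bar\mu$ and top coefficient $\diag(0,1/(\kappa\bar\mu))$. Hence $L(A)>0$.

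Take $n=\lfloor q/100\rfloor$. The set where $\|A_{2n}\|_{HS}^2<e^{3L(A)n}$ has measure $o(1)$. It consists of at most $4n$ arcs, since $\|A_{2n}\|^2_{HS}$ has degree at most $4n$. For $k$ in either interval, the points $\rho+(k-n)\alpha$ are $1/(2q)$-separated. So at most $4n+o(q)$ of them lie in this set, and some $k$ avoids it. For this $k$, \eqref{upper} and \eqref{basic} give $|\xi_k|\le e^{-L(A)n/2+o(n)}$. The neighbouring vectors obey the same bound.
\end{proof}

Keep the modes $k_-\le n\le k_+$ of the first row of $V$, call the result $(y,z)$, and put $Y_0=\left(\begin{smallmatrix}y&z\\-\bar z&\bar y\end{smallmatrix}\right)$. Then $Y_0\to V$ in $L^2$. By Lemma \ref{valley}, $DY_0(\cdot+\alpha)-Y_0g$ is a trigonometric polynomial of degree at most $q/4+1$ with coefficients $O(e^{-cq})$. Hence $\det Y_0(\cdot+\alpha)-\det Y_0=O(e^{-cq})$.

The degree of $\det Y_0$ is at most $q/2$, so its nonconstant coefficients are $O(e^{-cq})$ by \eqref{cf}. Its mean tends to $1$. As all degrees are $O(q)$, these errors remain exponentially small in $|\cdot|_r$, even after multiplication by $|Y_0|_r$, if $r>0$ is small and fixed. Therefore $Y=Y_0/\sqrt{\det Y_0}$ takes values in $SU(2)$ and satisfies
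\begin{equation}\label{Y}
Y\to V\text{ in }L^2,\quad \|Y'\|_\infty\le Cq,\quad Yg\,Y(\cdot+\alpha)^{-1}=e^{F}D,\quad |F|_r\le e^{-cq},
\end{equation}
with $F:\T\to su(2)$. The bound on $Y'$ comes from Bernstein's inequality.

\medskip\noindent\textbf{Step 2: Removal of non-resonant modes.}

Call mode $n$ of a diagonal entry resonant if $\|n\alpha\|<1/(8q)$. Call mode $n$ of the $(1,2)$ entry, and mode $-n$ of the $(2,1)$ entry, resonant if $\|2\rho+n\alpha\|<1/(8q)$. Let $\mathcal P$ be the projection onto the other modes. On its range, $\mathcal LX=X-DX(\cdot+\alpha)D^{-1}$ has an inverse of norm $O(q)$. Write
\[
\log\big(e^Xe^Fe^{-DX(\cdot+\alpha)D^{-1}}\big)=F+\mathcal LX+\mathcal N(X).
\]
Then $\mathcal N(0)=0$, and $\mathcal N$ has Lipschitz constant $O(q|F|_r)$ on the ball $|X|_r\le Cq|F|_r$. So $X\mapsto-\mathcal L^{-1}\mathcal P(F+\mathcal N(X))$ is a contraction on the $su(2)$-valued functions in this ball. Let $X$ be its fixed point, and replace $Y$ by $e^XY$. Then \eqref{Y} still holds, with a smaller $c$, and $F$ now has only resonant modes.

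Put $W=VY^{-1}$. Then $W\to I$ in $L^2$, and
\begin{equation}\label{W}
DW(x+\alpha)=W(x)e^{F(x)}D,\qquad
\|W(x+\alpha)-I\|\le\|W(x)-I\|+Ce^{-cq}.
\end{equation}

\medskip\noindent\textbf{Step 3: Control along long orbits.}

In the next lemma everything except $d$ depends on $m$.

\begin{lemma}\label{slow}
Let $0\ne\eta\to0$, $J=\lfloor1/|\eta|\rfloor$, $t_l=t_0+l\eta$ and $\Lambda=\diag(e^{i\phi},e^{-i\phi})$ with $\phi\in\R$. Let $G:\T\to SU(2)$ be within $O(|\eta|^3)$, in $C^1$, of a trigonometric polynomial of degree at most $d$. Suppose that $W_0,\dots,W_J\in SU(2)$ satisfy
\[
\Lambda W_{l+1}=W_lG(t_l)+O(|\eta|^3),\qquad \frac1J\sum_{l}\|W_l-I\|\to0.
\]
Then $\max_l\|W_l-I\|\to0$.
\end{lemma}
\begin{proof}
We begin with an estimate valid for both scalars and matrices. Let $P$ be a trigonometric polynomial of degree at most $d$, let $\Lambda'$ be unitary, and let $X_l$ be bounded with $J^{-1}\sum\|X_l-I\|\to0$. Then
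\begin{equation}\label{test}
X_lP(t_l)=\Lambda'(X_{l+1}-X_l)+\epsilon_l\ \ (0\le l<J)
\quad\Longrightarrow\quad
\|P\|_{C^1}\le\frac CJ\sum_l\|\epsilon_l\|+o(|\eta|).
\end{equation}
Indeed, multiply on the right by $\sin^2(\pi l/J)P(t_l)^*$, take traces and average over $l$. The left side has modulus at least $c\|P\|_{C^1}^2$, because all norms on polynomials of degree at most $d$ are equivalent. After summation by parts against $X_l-I$, the first term on the right is $o(|\eta|)\|P\|_{C^1}$. This proves \eqref{test}.

Write $G-\Lambda=P+O(|\eta|^3)$ and $\delta=|\sin\phi|$. We have
\[
W_lP(t_l)=\Lambda(W_{l+1}-W_l)+[\Lambda,W_l-I]+O(|\eta|^3),
\]
and the commutator has norm at most $2\delta\|W_l-I\|$. So $\|G-\Lambda\|_{C^1}=o(\delta+|\eta|)$ by \eqref{test}. Passing to subsequences, we need only consider two cases.

If $\delta=O(|\eta|)$, then $W_{l+1}=\Lambda^{-1}W_l\Lambda+o(|\eta|)$. Hence $\|W_l-I\|$ varies by $o(1)$ over $0\le l\le J$, and the claim follows.

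Suppose $\delta/|\eta|\to\infty$. The traceless part of $G$ is $\sin\phi\,(\diag(i,-i)+o(1))$ in $C^1$. So there is $\Omega:\T\to SU(2)$ with $\Omega=I+o(1)$ in $C^1$ and $\Omega^{-1}G\Omega=\diag(z,z^{-1})$, where $z(t)=e^{i\phi}+o(\delta)$. From $(z-e^{i\phi})(1-z^{-1}e^{-i\phi})=\tr(G-\Lambda)$ we get
\[
e^{-i\phi}z-1=(1+o(1))P_1+O(\eta^2),\qquad P_1=\frac{\tr P}{2i\sin\phi}.
\]
Let $x_l$ be the $(1,1)$ entry of $W_l\Omega(t_l)$. Then $e^{i\phi}x_{l+1}=z(t_l)x_l+o(|\eta|)$, so
\[
x_{l+1}-x_l=x_lP_1(t_l)+o(\|P_1\|_{C^1}+|\eta|).
\]
By \eqref{test}, $\|P_1\|_{C^1}=o(|\eta|)$. Thus $x_l$ varies by $o(1)$, and $x_l\to1$ uniformly in $l$. A matrix in $SU(2)$ whose $(1,1)$ entry is close to $1$ is close to $I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vmo}]
We claim that
\begin{equation}\label{max}
W^\sharp(x):=\max_{0\le n<Q}\|W(x+n\alpha)-I\|\to0\quad\text{in measure}.
\end{equation}
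Along indices with $Q\le q^2$ this follows from \eqref{W}. So assume $Q>q^2$, and put $\eta=qh$. Then $\eta\to0$. Also $|\eta|\ge1/(2Q)\ge e^{-Cq}$, since $\beta<\infty$.

Let $F_1$ consist of the modes $|n|\le Q/8$ of $F$, so that $F-F_1=O(e^{-cQ})$ on $\T$. By \eqref{cf2} there is $0\le k<q$ such that the entries of $F_1$ have Fourier supports in
\[
\begin{pmatrix}q\Z&k+q\Z\\-k+q\Z&q\Z\end{pmatrix}.
\]
This pattern is preserved by products and translations. It is therefore shared by
\[
G_1(x)=e^{F_1(x)}D\,e^{F_1(x+\alpha)}D\cdots e^{F_1(x+(q-1)\alpha)}D ,
\]
and $|G_1|_r\le C$. By \eqref{W}, $D^qW(x+h)=W(x)G_1(x)+O(e^{-cQ})$.

For real $x$ put $K(x)=\diag(e(kx/2),e(-kx/2))$. The formula $G(qx)=K(x)^{-1}G_1(x)K(x+h)$ defines $G:\T\to SU(2)$, with $\|\hat G(j)\|\le Ce^{-2\pi rq(|j|-1)}$. So $G$ satisfies the hypothesis of Lemma \ref{slow} with a fixed $d$. Moreover, $\widetilde W=K^{-1}WK$ satisfies
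\[
D^qK(h)\,\widetilde W(x+h)=\widetilde W(x)G(qx)+O(e^{-cQ}).
\]
By Markov's inequality, $J^{-1}\sum_{l=0}^J\|W(x+lh)-I\|=o(1)$ for $x$ outside a set of measure $o(1)$. For these $x$, Lemma \ref{slow} gives $\max_{l\le J}\|W(x+lq\alpha)-I\|=o(1)$. Since $J\ge\lfloor Q/q\rfloor$, \eqref{W} now yields \eqref{max}.

Fix $\varepsilon>0$. Given a short arc $\mathcal I$, choose $m$ with $\varepsilon/Q\le|\mathcal I|<\varepsilon/q$. By \eqref{cf}, the arcs $\mathcal I-n\alpha$, $0\le n<Q$, cover each point at most $2Q|\mathcal I|+1$ times. For each such $n$, $\int_{\mathcal I}\|W-I\|\le\int_{\mathcal I-n\alpha}W^\sharp$. Summing over $n$, we obtain
\[
\frac1{|\mathcal I|}\int_{\mathcal I}\|V-Y\|\le\Big(2+\frac1\varepsilon\Big)\int_\T W^\sharp=o(1).
\]
By \eqref{Y}, $Y$ oscillates by at most $C\varepsilon$ on $\mathcal I$. As $\varepsilon$ is arbitrary, $V\in\mathrm{VMO}$.
\end{proof}

\section{The proof of Theorem \ref{T1}}
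In this section $2\theta\notin\alpha\Z+\Z$. We may assume $\beta<\infty$. Indeed, if $\beta=\infty$, then $H_\theta$ has no eigenvalues by Gordon's argument \cite{AS}, and $|\psi_q|\ge(4\lambda)^{-q}/(\pi|h|)$ is unbounded.

We identify $u\in\ell^2(\Z)$ with $\sum u_nw^n\in L^2(\T)$. Then
\[
H_\theta f=(w+w^{-1})f+\lambda e(\theta)f(\cdot+\alpha)+\lambda e(-\theta)f(\cdot-\alpha).
\]

\begin{lemma}\label{irr}
A closed subspace $\mathcal M\subset L^2(\T)$ that is invariant under $H_\theta$ and under one of $w,w^{-1}$ is $\{0\}$ or $L^2(\T)$.
\end{lemma}
\begin{proof}
Passing to $\mathcal M^\perp$ if necessary, assume $w^{-1}\mathcal M\subset\mathcal M$, and apply (F1).

Suppose $\mathcal M=\mathbf 1_BL^2$. Applying $H_\theta$ to $\mathbf 1_B$ and $w\mathbf 1_B$, and using $e(2\alpha)\ne1$, we find that $\mathbf 1_B(\cdot+\alpha)=0$ a.e.\ off $B$. By ergodicity, $B$ has measure $0$ or $1$.

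Suppose $\mathcal M=\varphi H^2_-$ with $|\varphi|=1$. Put $\gamma_\pm=e(\pm\theta)\varphi(\cdot\pm\alpha)/\varphi$, so that $\gamma_-=\overline{\gamma_+(\cdot-\alpha)}$. Applying $H_\theta$ to $\varphi$ and $w^{-1}\varphi$ gives
\[
w+\lambda(\gamma_++\gamma_-)\in H^2_-,\qquad e(-\alpha)\gamma_++e(\alpha)\gamma_-\in wH^2_- .
\]
Hence $\gamma_\pm\in wH^2_-$, and $\gamma_+$ is a trigonometric polynomial. Being unimodular, it is a monomial. So the coefficient of $w$ in $\gamma_++\gamma_-$ has modulus $0$ or $1$. By the first inclusion this coefficient is $-1/\lambda$, a contradiction.
\end{proof}

On $L^2(\T,\C^2)$ define
\[
(ZF)(x)=\diag(e(\theta),e(-\theta))F(x+\alpha),\qquad
\mathcal T=w+\lambda(Z+Z^{-1}).
\]
Then $Zw=e(\alpha)wZ$ and $\mathcal T+w^{-1}=H_\theta\oplus H_{-\theta}$. Suppose that $F\in L^2(\T,\C^2)$ has two nonzero components and that
\begin{equation}\label{F}
(\mathcal T+\tau w^{-1})F=EF,\qquad\tau\in\{0,1\}.
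\end{equation}
There are two sources of such $F$:
\begin{itemize}
\item[(a)] if $\psi\in\ell^2$, take $F=\sum_{n\ge0}(\psi_n,\psi_{-n})^Tw^n$, with $\tau=0$ and $E=v_0$;
\item[(b)] if $H_\theta u=Eu$ and $0\ne u\in\ell^2$, take $F=\sum_{n\in\Z}(u_n,u_{-n})^Tw^n$, with $\tau=1$.
\end{itemize}
Let $\Theta$ be the matrix with columns $F$ and $w^{-1}ZF$. Let $\Gamma$ be the closed span of
\[
w^{-j}F\quad(j\ge0),\qquad w^{-j}ZF\quad(j\ge1),
\]
and let $\Pi$ be the orthogonal projection onto $\Gamma$.

\begin{theorem}\label{sub}
\begin{itemize}
\item[(i)] $\Gamma$ is invariant under $w^{-1}$ and $\mathcal T$. Hence $\Pi$ commutes with $H_\theta\oplus H_{-\theta}$.
\item[(ii)] $w\det\Theta$ is a nonzero constant, and $\Pi-P_-$ is compact.
\item[(iii)] Every nonzero element of $\Gamma$ or of $\Gamma^\perp$ has two nonzero components.
\end{itemize}
\end{theorem}
\begin{proof}
(i) Put $E_0=E-\tau w^{-1}$ and $E_1=E-\tau e(-\alpha)w^{-1}$. By \eqref{F},
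\begin{equation}\label{ZZ}
\lambda Z^{-1}F=(E_0-w)F-\lambda ZF,\qquad
\lambda Z^2F=(E_1-e(\alpha)w)ZF-\lambda F.
\end{equation}
Therefore
\begin{align*}
\mathcal T(w^{-j}F)&=(1-e(j\alpha))w^{1-j}F+e(j\alpha)E_0w^{-j}F-2i\lambda\sin(2\pi j\alpha)w^{-j}ZF,\\
\mathcal T(w^{-j}ZF)&=(1-e(\alpha-j\alpha))w^{1-j}ZF+e(-j\alpha)E_1w^{-j}ZF+2i\lambda\sin(2\pi j\alpha)w^{-j}F.
\end{align*}
The only terms that could leave $\Gamma$ occur for $j=0$ in the first line and for $j=1$ in the second. Their coefficients vanish.

(ii) By \eqref{ZZ}, the rows $R_+,R_-$ of the matrix $(F,ZF)$ satisfy
\[
e(\pm\theta)R_\pm(x+\alpha)=R_\pm(x)\begin{pmatrix}0&-1\\1&\lambda^{-1}(E_1-e(\alpha)w)\end{pmatrix}.
\]
By ergodicity, both rows are nonzero a.e.\ and $\det(F,ZF)$ is constant. If this constant were zero, we would have $R_+=\varphi R_-$ with $\varphi\ne0$ and $\varphi(x+\alpha)=e(-2\theta)\varphi(x)$. That forces $2\theta\in\alpha\Z+\Z$. So $w\det\Theta$ is a nonzero constant.

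In particular $\Theta^{-1}\in L^2$. It follows that $\Theta^{-1}\Gamma\subset H^1_-$, and so $\bigcap w^{-j}\Gamma=\{0\}$. By (F1), $\Gamma=UH^2_-$, and $U(x)\in U(2)$ because $\Theta(x)$ has rank two. The matrix $\Phi=U^{-1}\Theta$ lies in $H^2_-$. So does $\Phi^{-1}=\Theta^{-1}U$, which belongs to $H^1_-\cap L^2$. The function $\det\Phi$ has constant modulus, and both it and its reciprocal lie in $H^1_-$. Its complex conjugate thus lies in $H^1_-$ too, so it is constant. We may therefore normalize $\det U=w^{-1}$.

By \eqref{ZZ}, $Z\Theta=\Theta B$ with
\[
B=\begin{pmatrix}0&-e(-\alpha)w^{-1}\\ w&\lambda^{-1}(e(-\alpha)E_1-w)\end{pmatrix}.
\]
The function
\[
g=e(\alpha/2)\,U^{-1}(ZU)=e(\alpha/2)\,\Phi B\,\Phi(\cdot+\alpha)^{-1}
\]
takes values in $SU(2)$ and lies in $wH^1_-$. The entries of an $SU(2)$ matrix come in complex conjugate pairs, up to sign. Hence $g$ is a trigonometric polynomial of degree at most one. Moreover $\hat g(1)=e(\alpha/2)\hat\Phi(0)\hat B(1)\hat\Phi(0)^{-1}$, so $|\tr\hat g(1)|=1/\lambda$.

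Now $V=\diag(1,w)U$ takes values in $SU(2)$ and satisfies \eqref{coh} with $\rho=\theta+\alpha/2$. By Theorem \ref{vmo} and (F2), $U$ commutes with $P_-$ modulo compact operators. Since $\Pi=UP_-U^*$, this proves (ii).

(iii) Lemma \ref{irr} applies to $\{f:(f,0)\in\Gamma\}$ and to $\{f:(f,0)\in\Gamma^\perp\}$. By (ii), neither space is all of $L^2(\T)$, so both are zero. The same argument with $H_{-\theta}$ applies to the other component.
\end{proof}

\begin{remark}
If $F$ has s ummable Fourier coefficients, \S3 is not needed. Then $\Gamma$ is the range of the idempotent $\mathcal E=\Theta P_-\Theta^{-1}$, which is a compact perturbation of $P_-$, and $\Pi=\mathcal E(\mathcal E+\mathcal E^*-1)^{-1}$. In particular, this section alone gives a short proof of Anderson localization for $L>R$ and $2\theta\notin\alpha\Z+\Z$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{T1}(i)]
Suppose $\psi\in\ell^2$, and take $F$ from (a). The upper left block $\Pi_{11}$ of $\Pi$ commutes with $H_\theta$. By Theorem \ref{sub}(ii), the self-adjoint operator $\Pi_{11}-\Pi_{11}^2$ is compact. It is injective by Theorem \ref{sub}(iii), since $\Pi_{11}f=f$ means $(f,0)\in\Gamma$ and $\Pi_{11}f=0$ means $(f,0)\in\Gamma^\perp$. So its eigenspaces are finite dimensional and span $L^2(\T)$. They are invariant under $H_\theta$, which therefore has pure point spectrum.

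Conversely, suppose $H_\theta$ has an eigenvalue, and take $F$ from (b). By Theorem \ref{sub}(ii), $P_-:\Gamma\to H^2_-$ is Fredholm. Discarding the modes $-N,\dots,0$ raises its index by $2N+2$. So for large $N$ the space
\[
\mathcal K=\{G\in\Gamma:\ \hat G(n)=0\text{ for }n<-N\}
\]
is nonzero and finite dimensional. It is invariant under $\mathcal T$, and hence contains an eigenvector $(f^+,f^-)$ of $\mathcal T$, with eigenvalue $E'$. Both components are nonzero by Theorem \ref{sub}(iii), and their coefficients satisfy
\[
(E'-v_{\pm n})f^\pm_n=f^\pm_{n-1}.
\]
Let $k$ and $k'$ be the first indices at which $f^+$ and $f^-$ are nonzero. Then $E'=v_k=v_{-k'}$. The $v_n$ are distinct, so $k'=-k$ and
\begin{equation}\label{fpm}
f^\pm_{\pm k+n}=f^\pm_{\pm k}\,\psi_{\pm n}(\theta+k\alpha),\qquad n\ge0.
\end{equation}
Thus $\psi(\theta+k\alpha)\in\ell^2$, and $\psi(\theta)\in\ell^2$ by Lemma \ref{shift}.
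\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}(ii)]
Assume that $F$, taken from (a) or (b), has Fourier coefficients in $\ell^1_\omega$. Then so do $\Theta^{\pm1}$ and their adjoints, because $\det\Theta$ is a monomial. Let $P_{>M}$ and $P_{<-M}$ be the Fourier projections, with $M>0$. Since $\Theta^{-1}\Gamma\subset H^2_-$ and $P_-\Theta^*\Gamma^\perp=0$,
\begin{align*}
P_{>M}G&=P_{>M}\Theta P_-\Theta^{-1}G&&(G\in\Gamma),\\
P_{<-M}G&=P_{<-M}(\Theta^*)^{-1}(1-P_-)\Theta^*G&&(G\in\Gamma^\perp).
\end{align*}
The operators on the right tend to zero in norm as $M\to\infty$, on both $\ell^2$ and $\ell^1_\omega$. Indeed, their norms are controlled by the $\ell^1_\omega$ tails of $\Theta^{\pm1}$.

In case (b), every $G\in\mathcal K$ thus solves an equation $G=G_0+KG$. Here $G_0$ is a trigonometric polynomial, and $K$ has norm less than $1$ on both spaces. The Neumann series gives $G\in\ell^1_\omega$. So $\psi\in\ell^1_\omega$ by \eqref{fpm} and Lemma \ref{shift}.

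In case (a), the spectrum is pure point by part (i). Let $f$ be an eigenfunction. Eigenvalues are simple, so $\Pi(f,0)=(tf,f')$ for some $f'$ and some $t$, and $0<t<1$ by Theorem \ref{sub}(iii). The vector $G=(f,f')$ satisfies $\diag(t,1)G\in\Gamma$ and $\diag(1-t,-1)G\in\Gamma^\perp$. The two identities above again give an equation $G=G_0+KG$ of the same kind. Hence $f\in\ell^1_\omega$.
\end{proof}

\section{The proof of Theorem \ref{T2}}
By Lemma \ref{shift} we may assume $2\theta\equiv\iota\alpha\pmod1$ with $\iota\in\{0,1\}$. Then the reflection $n\mapsto-\iota-n$ carries the potential with phase $\theta+t$ to the one with phase $\theta-t$. For $\varepsilon>0$ put
\[
\delta(\varepsilon)=\frac{\varepsilon^2\min(1,L)}{20},\qquad
\varepsilon_0=\frac{\min(1,L)}{40},\qquad \delta_0=\delta(\varepsilon_0).
\]
Call $m$ \emph{resonant} if $Q>e^{\delta_0q}/2$. If $m$ is not resonant, then $a_m\le e^{-cq}$.

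\begin{lemma}\label{series}
$\psi\in\ell^2$ if and only if $\sum a_m^2<\infty$.
\end{lemma}
\begin{proof}
Here $s_j=\sigma_{j+\iota}$. Since $S_{n+1}\le2S_n$, the condition $\psi\in\ell^2$ is equivalent to $\sum t_n^2<\infty$, where $t_n=\lambda^{-n}S_n^{-2}$. Let $n=lq+j<Q$ with $l\ge1$ and $0\le j<q$. If $m$ is not resonant, Lemma \ref{sine} gives $S_n\ge(e^{-o(q)}|h|)^{l+1}$, so $t_n\le e^{-cn}$.

Let $m$ be resonant and fix a large $K$. For $l\le q^K$ we compare with the frequency $p_m/q$, and use $\prod_{i=1}^{q-1}2\sin(\pi i/q)=q$. This gives
\[
S_n=(1+o(1))(2\pi q|h|)^l\,l!\,S_j .
\]
In particular $t_q\asymp a_m$, which proves the ``only if'' part. Also $t_n\le2(Ca_m)^lt_j$.

Now assume $\sum a_m^2<\infty$, and let $l>q^K$. Split $[1,n]$ into $l$ blocks of length $q$ and a remainder. By \eqref{cf}, the smallest factors of the $l$ blocks have product at least $l!\,|h|^l$. So $S_n\ge q^{-Cl}\,l!\,|h|^{l+1}e^{-o(q)}$ by Lemma \ref{sine}. As $h^{-2}\le Cq^2\lambda^q$, we get $t_n\le e^{Cq}q^{Cl}/l!^2\le e^{-l}$ if $K$ is large. Altogether, for all large $m$,
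\[
\sum_{n<Q}t_n^2\le(1+Ca_m^2)\sum_{n<q}t_n^2+e^{-cq},
\]
and the series converges.
\end{proof}

Let $u$ be a real solution of $H_\theta u=Eu$ with $|u_n|\le C(1+|n|)$, so that $E$ lies in the spectrum. Put $\xi_n=(u_n,u_{n-1})^T$, normalize $|\xi_0|=1$, and let
\[
A(x)=\begin{pmatrix}E-2\lambda\cos2\pi x&-1\\1&0\end{pmatrix},\qquad
\xi_{k+n}=A_n(\theta+k\alpha)\xi_k .
\]
By Bernstein's inequality, \eqref{upper} also holds for the first two derivatives of $A_n$. Below, $o(\cdot)$ may depend on $u$.

\medskip\noindent\textbf{Step 1: Decay away from the multiples of $q$.}

\begin{lemma}\label{reg}
Let $0<\varepsilon\le\varepsilon_0$, $\delta=\delta(\varepsilon)$ and $N=\lfloor\varepsilon q\rfloor$. For large $m$, if $\|(k-j)\alpha\|\ge e^{-\delta q}$ for all $|j|\le2N$, then
\begin{equation}\label{step}
|\xi_k|\le\max_{N/2\le|j|\le2N}e^{-(L-\varepsilon)|j|}|\xi_{k+j}| .
\end{equation}
\end{lemma}
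\begin{proof}
Let $n=\lfloor\varepsilon N/4\rfloor$, and let $M(t)$ be the transfer matrix across $[-n-\iota,n]$ at phase $\theta+t$. Applying \eqref{basic} to $\xi_0$ gives $\|M(0)\|\le e^{Ln+o(n)}$. By the reflection, the diagonal entries of $M$ are even in $t$, and $M_{21}(t)=-M_{12}(-t)$. Differentiating $\det M=1$ twice at $0$ therefore gives
\[
\|M'(0)\|^2\le C\|M(0)\|\,\|M''(0)\|\le e^{3Ln+o(n)}.
\]
Fix $t=e^{-2\delta q}$, so that $t\ge e^{-Ln/2}$. By Taylor's formula, $\|M(\pm t)\|\le t^2e^{2Ln+o(q)}$.

Let $P$ be the $(1,1)$ entry of $A_{2N}$. It is a trigonometric polynomial of degree $2N$ whose top coefficient has modulus $\lambda^{2N}$. Take the $4N+1$ nodes
\[
\theta\pm t-j\alpha\quad(n<j<2N-n),\qquad \theta+(k+i-N)\alpha\quad(|i|\le2n+1).
\]
Lagrange interpolation gives
\[
\lambda^{2N}\le\sum_y|P(y)|\prod_{y'\ne y}|2\sin\pi(y-y')|^{-1},
\]
where $y,y'$ run over the nodes. The nodes form three orbit segments, to each of which we apply Lemma \ref{sine}.

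If $y$ belongs to the first two segments, then $|P(y)|\le t^2\lambda^{2N}e^{o(q)}$, and the product of inverse sines is at most $t^{-1}e^{\delta q+o(q)}$. These terms are negligible. If $y$ belongs to the third segment, the product is at most $e^{2\delta q+o(q)}$. So for some $|i|\le2n+1$,
\[
\|A_{2N}(\theta+(k+i-N)\alpha)\|\ge\lambda^{2N}e^{-2\delta q-o(q)}.
\]
Apply \eqref{basic} to $\xi_k$, and use \eqref{upper} and $2\delta<\varepsilon^2/2$.
\end{proof}

Suppose $m$ is not resonant. By \eqref{cf}, Lemma \ref{reg} with $\varepsilon=\varepsilon_0$ applies at all sites with $q/20<|k|\le Q/5$. Iterating \eqref{step} from $k$ until we leave $\{k':|k|/2\le|k'|\le2|k|\}$, we get
\begin{equation}\label{nonres}
|\xi_k|\le e^{-c|k|},\qquad q/10<|k|\le Q/10 .
\end{equation}
Suppose $m$ is resonant, and put $r_l=|\xi_{lq}|$. By \eqref{cf2}, the lemma applies for every $\varepsilon\le\varepsilon_0$ when $|k|\le Q/5$ and $\dist(k,q\Z)>2N$. Iterate \eqref{step} until we are within $2N$ of $q\Z$, and then use \eqref{upper}. Since $\varepsilon$ is arbitrary, we obtain, uniformly for $|l|\le Q/(6q)$ and $0\le j\le q$,
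\begin{equation}\label{between}
|\xi_{lq+j}|\le e^{o(q)}\big(r_le^{-Lj}+r_{l+1}e^{-L(q-j)}\big).
\end{equation}

\medskip\noindent\textbf{Step 2: The recurrence along the multiples of $q$.}

\begin{lemma}\label{rec}
For large resonant $m$ there are real numbers $d_l$, $|l|\le l_*:=\lfloor Q/(7q)\rfloor$, such that
\[
|d_l\xi_{lq}-\xi_{(l+1)q}-\xi_{(l-1)q}|\le o(1)(r_{l-1}+r_l+r_{l+1}),\qquad |d_l-d_0|\asymp l^2/a_m .
\]
The first bound is uniform in $l$, and the constants in the second are absolute.
\end{lemma}
\begin{proof}
For an integer $b=q/2+O(1)$, put $\Delta_b(t)=\tr A_q(\theta+t-b\alpha)$. Let $M_1=A_b(\theta+lh-b\alpha)$ and $M_2=A_{q-b}(\theta+lh)$. Since $X+X^{-1}=(\tr X)I$ for $X=M_1M_2$,
\[
\Delta_b(lh)\xi_{lq}=M_1\xi_{(l+1)q-b}+M_2^{-1}\xi_{lq-b}.
\]
If the phase in $M_1$ is shifted by $h$, the first term becomes $\xi_{(l+1)q}$. By telescoping and \eqref{between}, the change is at most
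\[
|h|\sum_{j=1}^be^{Lj+o(q)}|\xi_{(l+1)q-j}|\le|h|e^{o(q)}(r_l+r_{l+1}).
\]
In the same way, the second term is within $|h|e^{o(q)}(r_l+r_{l-1})$ of $\xi_{(l-1)q}$. Here $|h|e^{o(q)}\to0$, as $m$ is resonant. The reflection gives $\Delta_b(-t)=\Delta_{b'}(t)$ with $b'=q-b-1+\iota$. So the first claim holds with
\[
d_l=\Delta(lh),\qquad \Delta(t)=\tfrac12\big(\Delta_b(t)+\Delta_b(-t)\big)=\sum_{j=0}^qc_j\cos2\pi jt .
\]

The top coefficient of $\Delta_b$ has square $\lambda^{2q}e((\iota+q-1-2b)h)$. Thus $|c_q|=2\lambda^q(1+O(h))$. Next,
\[
\tr A_q(x+\alpha)-\tr A_q(x)=\tr\big[(A(x+h)-A(x))A_{q-1}(x+\alpha)\big]=O(|h|\lambda^qe^{o(q)}).
\]
By \eqref{cf}, this gives $|c_j|\le|h|\lambda^qe^{o(q)}$ for $0<j<q$. Hence $|\Delta(t)-\Delta(0)|\asymp\lambda^qq^2t^2$ for $|t|\le1/(7q)$, which is the second claim.
\end{proof}

\medskip\noindent\textbf{Step 3: Conclusion.}

\begin{proof}[Proof of Theorem \ref{T2}]
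Suppose first that $u\in\ell^2$. Then $r_{\pm1},r_2\to0$ and $r_0=1$. For resonant $m$, Lemma \ref{rec} at $l=0$ gives $d_0=o(1)$. At $l=1$ it then gives $(C/a_m+o(1))r_1\ge1/2$, that is,
\[
|\xi_{q_m}|\ge c\min(a_m,1).
\]
Hence $\sum a_m^2<\infty$. If $u$ decays exponentially, then $a_m\le e^{-cq_m}$ for all large $m$, so $L>2\beta$.

Conversely, suppose $\sum a_m^2<\infty$. Let $\mu$ be the trace of the $2\times2$ spectral measure of $H_\theta$ associated with the sites $0,-1$. Its matrix density is nonnegative with trace one. Choose $\xi_0(E)$ measurably as a real unit eigenvector of the density for its largest eigenvalue, which is at least $1/2$. The corresponding solutions satisfy $\int|\xi_n(E)|^2d\mu(E)\le4$ for all $n$. So for $\mu$-a.e.\ $E$,
\[
\sum_n\frac{|\xi_n|^2}{1+n^2}<\infty,\qquad
\sum_ma_m^2\big(|\xi_{q_m}|^2+|\xi_{-q_m}|^2\big)<\infty .
\]
Fix such an $E$. We show that $u\in\ell^2$.

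Let $m$ be large and resonant. Since $a_mr_{\pm1}\to0$, Lemma \ref{rec} gives $d_0=o(1/a_m)$. So $|d_l|\ge c/a_m$ for $l\ne0$, and
\[
r_l\le Ca_m\max(r_{l-1},r_{l+1}),\qquad 0<|l|\le l_*.
\]
Iterating, and using $r_{\pm(l_*+1)}\le CQ$, we obtain
\begin{equation}\label{rl}
r_l\le(Ca_m)^{|l|}+Q^{-2},\qquad |l|\le\frac{Q}{10q}+2 .
\end{equation}

Put $j_0=\lfloor\delta_0q/(4L)\rfloor$. By \eqref{between} and \eqref{rl}, the sites $|k|\le Q/10$ with $|k|>q^3$ or $\dist(k,q\Z)>j_0$ contribute $O(e^{-cq})$ to $\sum|\xi_k|^2$.

The remaining sites are $k=lq+j$ with $|l|\le q^2$ and $|j|\le j_0$. Since $|h|\le2e^{-4Lj_0}$, telescoping gives
\[
\xi_{lq+j}=A_j(\theta)\xi_{lq}+O(e^{-2Lj_0}).
\]
By \eqref{between}, $\xi_{j_0}$ and $\xi_{lq+j_0}$ have size at most $e^{-Lj_0+o(q)}$. Therefore
\[
|\det(\xi_0,\xi_{lq})|=|\det(\xi_{j_0},A_{j_0}(\theta)\xi_{lq})|\le e^{-2Lj_0+o(q)}.
\]
So $\xi_{lq}=\gamma_l\xi_0+O(e^{-2Lj_0+o(q)})$ with $|\gamma_l|\le r_l$. It follows that $\xi_{lq+j}=\gamma_l\xi_j+O(e^{-cq})$. Together with \eqref{rl}, this yields
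\[
\sum_{|k|\le Q/10}|\xi_k|^2\le(1+Ca_m^2)\sum_{|k|\le q/10}|\xi_k|^2+e^{-cq}.
\]
By \eqref{nonres}, the same inequality holds for large non-resonant $m$. Hence $u\in\ell^2$.

Thus $\mu$-a.e.\ $E$ is an eigenvalue, and the spectrum is pure point. With Lemma \ref{series}, this proves Theorem \ref{T2}, and with it the Main Theorem.
\end{proof}

We end with the form of the criterion when there are no frequency resonances. It decides the borderline case of the transition in phase found in \cite{JL2}.

\begin{corollary}\label{cor}
Let $|\lambda|>1$, $\beta(\alpha)=0$ and $2\theta\notin\alpha\Z+\Z$. Then $H_{\lambda,\alpha,\theta}$ has pure point spectrum if $\sum_{k\ne0}b_k^2<\infty$, where
\[
b_k=\frac1{|\lambda|^{|k|}\,S_{|k|}^2\,\|2\theta+k\alpha\|},
\]
and purely singular continuous spectrum otherwise.
\end{corollary}
\begin{proof}
For $\beta=0$ we have $\min_{0<j\le n}\|j\alpha\|=e^{-o(n)}$, and a product of $n$ consecutive factors $|2\sin\pi(x+j\alpha)|$ with the smallest one removed is $e^{o(n)}$ \cite[Lemma 2.2]{GJ2}. Hence $S_n=e^{o(n)}$ and
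\begin{equation}\label{last}
|\psi_{\pm n}|=e^{-Ln+o(n)}\Big/\min_{1\le j\le n}\|2\theta\pm j\alpha\| .
\end{equation}
Call $k\ne0$ singular if $\|2\theta+k\alpha\|\le e^{-L|k|/2}$. The remaining $b_k$ are exponentially small.

Let $k>0$ be large and singular; negative $k$ are treated symmetrically. Up to factors $1+O(e^{-ck})$, we have $s_{k+j}=\sigma_j$ for $0<|j|\le k$, and $\sigma_{k+j}=s_{-j}$ for $0\le j\le k$. So
\[
|\psi_k|\asymp b_k,\qquad |\psi_{k+j}|\asymp b_k|\psi_{-j}|\quad(0\le j<k).
\]
Thus $\psi\in\ell^2$ implies $\sum b_k^2<\infty$.

Conversely, suppose $\sum b_k^2<\infty$. Then $\|2\theta+k\alpha\|\ge e^{-L|k|-o(|k|)}$. By \eqref{last}, $|\psi_n|\le e^{-L|n|/3}$ for large $|n|$, unless $1\le n/k<2$ for some singular $k$. So $T_N=\sum_{|n|<N}\psi_n^2$ satisfies $T_N\le C+C\sum_{0<|k|<N}b_k^2T_{|k|}$, and it is bounded by Gronwall's inequality. The corollary now follows from the Main Theorem.
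\end{proof}

\end{document}
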